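\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\FPC}{\mathrm{FPC}}
\newcommand{\NP}{\mathrm{NP}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\eqk}{\equiv_{C^k}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\PE}{\widetilde{\mathbb{E}}}
\newcommand{\sos}{\mathrm{sos}}

\title{Optimal Inapproximability of Cliques and Colourings\\ in Counting Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how well the clique number, independence number and chromatic number of an $n$-vertex graph can be approximated in counting logic with $k$ variables, or equivalently by the $(k-1)$-dimensional Weisfeiler--Leman algorithm. For all three, the best ratio is $(n/k)^{1-o(1)}$ as $n/k$ grows. In particular, fixed-point logic with counting ($\FPC$) cannot approximate any of them within $n^{1-\epsilon}$, where previously constant factors had been excluded. The same trade-off holds for the largest induced subgraph with any non-trivial hereditary property. Our construction also lets us choose where the gap lies. We show that $k$ variables cannot separate the $n^{\epsilon}$-colourable graphs from those with independence number $O(k)$, and that polynomially many variables are needed to separate graphs of polylogarithmic chromatic number from graphs that need $n^{1-\epsilon}$ colours. All results are unconditional.
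\end{abstract}

\section{Introduction}

Maximum clique and graph colouring are the standard examples of problems for which almost no approximation is possible. Following the connection with probabilistic proof systems found by Feige et al.~\cite{FGLSS}, H{\aa}stad~\cite{Hastad} showed that the clique number of an $n$-vertex graph is hard to approximate within $n^{1-\epsilon}$, and Feige and Kilian~\cite{FK} did the same for the chromatic number. Zuckerman~\cite{Zuckerman} turned both into $\NP$-hardness results. Lund and Yannakakis~\cite{LY} showed that finding a largest induced subgraph with a non-trivial hereditary property is always hard to approximate, and here too the factor is $n^{1-\epsilon}$~\cite{FeigeKogan}.

Atserias and Dawar~\cite{AD} proposed asking such questions of \emph{fixed-point logic with counting} ($\FPC$). This logic can express linear and semidefinite programming, and yet its limits can be established without any complexity-theoretic assumption. To do so, one exhibits two graphs whose optima are far apart but which agree on all sentences of $C^k$, the $k$-variable logic with counting. For independent sets and colourings, the strongest results of this kind that we know of are due to Dawar and Moln\'ar~\cite{DM}, and they exclude every constant approximation ratio. Equivalent graphs have also recently been shown to be far apart in edit distance, for $k=o(\log n)$~\cite{Edit}. On the other side, it is easy to see that $k$ variables give a ratio of about $n/k$. Thus, for fixed $k$, the whole range between constant and linear ratios remained open.

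In this paper we show that the easy bound has the right exponent, for every $k$. Writing $r=n/k$, we construct $C^k$-equivalent graphs on $n$ vertices whose independence numbers, and also whose chromatic numbers, differ by a factor
\[ r\,/\,2^{O(\sqrt{\log r\log\log r})}. \]
So the number of variables needed for an approximation ratio $\rho$ is $n/\rho^{1+o(1)}$. We obtain the same bound for every non-trivial hereditary property, such as being planar, bipartite or perfect.

The construction has a parameter that moves the gap, and its two extremes are of particular interest. At one extreme, an $n^{\epsilon}$-colourable graph is $C^k$-equivalent to a graph with no independent set of size $ak$, where $a$ depends only on $\epsilon$. This is optimal up to the value of $a$, since $k$ variables suffice to assert that there is an independent set of size $k$. At the other, a graph with polylogarithmic chromatic number is equivalent, for polynomially large $k$, to one that needs $n^{1-\epsilon}$ colours. As far as we are aware, the latter separation is not known to be $\NP$-hard.

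These results should be set against what is known for semidefinite programming. Feige~\cite{Feige} showed that the Lov\'asz function has a gap of $n/2^{O(\sqrt{\log n})}$. Tulsiani~\cite{Tulsiani} obtained gaps of $n/2^{O(\sqrt{\log n\log\log n})}$ for independent set and chromatic number at $2^{\Omega(\sqrt{\log n\log\log n})}$ levels of the Lasserre hierarchy. Braun, Pokutta and Roy~\cite[Theorem~8.1]{BPR} give a gap of $n^{1-\gamma}$ for independent set at $\Omega(n^{\gamma})$ levels. Such bounds do not yield lower bounds for counting logic, since the known simulation goes the other way~\cite{DW,AO}. Indeed, random graphs are hard for the Lasserre hierarchy~\cite{BHKKMP}, but almost all graphs are identified up to isomorphism in $C^2$~\cite{BES}. Our graphs are hard in both senses. They give a Lasserre gap of $(n/k)^{1-o(1)}$ at every degree $k$, and a value of $n^{1-\epsilon}$ on graphs with independence number $O(k)$. To our knowledge, the latter is new for the hierarchy as well.

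The proof combines several established techniques. We take the conflict graph~\cite{FGLSS} of a system of linear equations and compare it with that of the homogeneous system, as in~\cite{ABD,AD}. The constraints are cosets of a code with large dual distance, as in~\cite{Tulsiani,BCGVZ}. Local consistency is derived from expansion in the manner of~\cite{BW,Grigoriev,Schoenebeck}, and the idea of covering the vertices by many solutions to bound the chromatic number comes from~\cite{FK}. What we add is a choice of system for which no gap amplification is needed. Its constraints have arity $O(\log r)$, and each argument ranges over its own pool of variables, whose size may be as small as $O(k)$. The size of the pools alone then bounds the independence number.

Section~\ref{sec:prelim} fixes notation and recalls what we need about counting logic. Section~\ref{sec:construction} states the main theorem, defines the graphs and estimates their parameters. We prove that they are indistinguishable in Section~\ref{sec:indist} and draw the consequences in Section~\ref{sec:conseq}.

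\section{Preliminaries}\label{sec:prelim}

\subsection{Graphs and Codes}

Graphs are finite, simple and undirected. We write $\alpha(G)$, $\omega(G)$ and $\chi(G)$ for the independence, clique and chromatic numbers of $G$. If $G$ has $n$ vertices, then $\alpha(G)\chi(G)\ge n$. Logarithms are to base $2$, and $[m]=\{1,\dots,m\}$. We frequently use the estimate $\sum_{i\le d}\binom{N}{i}\le(\ee N/d)^d$ for $1\le d\le N$.

The \emph{weight} $|u|$ of a vector $u$ over $\Ft$ is the size of its support. A \emph{code} is a subspace $C\subseteq\Ft^K$, and $C^\perp$ is its dual. We need the following form of the Gilbert--Varshamov bound.

\begin{lemma}\label{lem:code}
For $1\le d\le K$ there is a code $C\subseteq\Ft^K$ with $|C|\le 2(\ee K/d)^d$ such that every non-zero vector of $C^\perp$ has weight greater than $d$.
\end{lemma}
\begin{proof}
Let $C$ be spanned by $f=\lceil d\log(\ee K/d)\rceil$ independent uniformly random vectors. A given non-zero vector lies in $C^\perp$ with probability $2^{-f}$, and there are fewer than $2^f$ non-zero vectors of weight at most $d$.
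\end{proof}

\subsection{Counting Logic}

The logic $C^k$ consists of the first-order formulas with at most $k$ variables, in which quantifiers of the form ``there are at least $i$ elements'' are allowed. We write $G\eqk H$ if $G$ and $H$ satisfy the same sentences of $C^k$. For $k\geq 2$, this holds exactly when the $(k-1)$-dimensional Weisfeiler--Leman algorithm fails to distinguish them~\cite{CFI}. The relation is preserved when both graphs are complemented. Also, if $G\eqk H$, then the two graphs have the same induced subgraphs on at most $k$ vertices, up to isomorphism.

The only fact we use about $\FPC$ is that every class it defines is closed under $\eqk$ for some fixed $k$ (see~\cite{Dawar}). More generally, the \emph{counting width} of a class of graphs maps $n$ to the least $k$ for which the $n$-vertex members of the class are closed under $\eqk$.

\paragraph*{The Bijective Game}
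This game is played on two graphs $G$ and $H$ of the same order, with $k$ pairs of pebbles. In each round, Spoiler lifts a pair and Duplicator names a bijection $g:V(G)\to V(H)$. Spoiler then places the pair on $v$ and $g(v)$, for a vertex $v$ of his choice. He wins if the pebbled pairs do not form a partial isomorphism. Hella~\cite{Hella} showed that $G\eqk H$ if, and only if, Duplicator can play forever without losing.

\subsection{Approximation with $k$ Variables}

Let $\pi$ be a graph parameter with positive values. A \emph{$\rho$-approximation of $\pi$ with $k$ variables}, on graphs of order $n$, is a function $\pi'$ that is invariant under $\eqk$ and satisfies $\pi'\le\pi\le\rho\pi'$. We make no demand that $\pi'$ be efficiently computable. The best choice of $\pi'$ is the minimum of $\pi$ over each equivalence class, so the best ratio is as follows.

\begin{definition}
For $1\le k\le n$, let $\rho_\pi(n,k)$ be the maximum of $\pi(G)/\pi(H)$ over all $n$-vertex graphs $G$ and $H$ with $G\eqk H$.
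\end{definition}

An approximation definable in $\FPC$ uses a fixed number of variables. Its ratio is therefore at least $\rho_\pi(n,k)$ for some constant $k$.

\section{The Construction}\label{sec:construction}

Our results on cliques, independent sets and colourings all follow from one statement, in which $a$ is the parameter that positions the gap.

\begin{theorem}\label{thm:main}
Let $n$ and $k$ be positive integers, let $r=n/k$, and let $a$ be a real number with $2^{30}\le a\le r$. Put
\[ c=(\log a)^{20\log r/\log a}=r^{20\log\log a/\log a}. \]
There are graphs $G$ and $H$ on $n$ vertices such that
\[ G\eqk H,\qquad \chi(G)\le c\qquad\text{and}\qquad\alpha(H)\le ak. \]
\end{theorem}

We have made no attempt to optimize the constants. Fix $n$, $k$ and $a$ as in the theorem for the rest of this section and the next. We also fix a positive integer $L$. The theorem needs only $L=1$, and larger values are used in Section~\ref{sec:hereditary}.

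\subsection{Parameters}

Set
\[ K=\lceil 3\log r\rceil,\qquad h=\Big\lceil\frac{K}{\log a}\Big\rceil,\qquad \ell=\Big\lfloor\frac{ak}{4}\Big\rfloor,\qquad t_0=\Big\lceil\frac{kK}{h}\Big\rceil. \]
Since $30\le\log a\le\log r$, we have
\begin{equation}\label{eq:params}
\frac Kh\le\log a,\qquad 4h\le\frac{20\log r}{\log a}\le K,\qquad \ell\ge\frac{ak}{5}\ge k,\qquad k\le t_0\le\frac{2kK}{h}.
\end{equation}
Let $C\subseteq\Ft^K$ be the code given by Lemma~\ref{lem:code} for $d=4h$. As $2(\ee/4)^{4h}\le1$,
\begin{equation}\label{eq:code}
|C|\le 2\Big(\frac{\ee}{4}\log a\Big)^{4h}\le(\log a)^{4h}\le c.
\end{equation}

Our variables take values in $Q=\Ft^L$, and we write $q=|Q|$. Define
\[ C_L=\Big\{w\in Q^K \;\Big|\; \sum_{j\in[K]}\nu_jw_j=0\text{ for all }\nu\in C^\perp\Big\}. \]
A member of $C_L$ is just $L$ words of $C$ written side by side, so $|C_L|=|C|^L$. The number of constraints is $m=\lfloor n/|C_L|\rfloor$.

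\subsection{A Sparse System of Constraints}

The set of variables is $X=[K]\times[\ell]$, which we think of as $K$ pools of size $\ell$. A \emph{frame} is a sequence of functions $\sigma_1,\dots,\sigma_m:[K]\to[\ell]$. It assigns to each constraint $i\in[m]$ one variable from each pool, namely those in
\[ X_i=\{(j,\sigma_i(j))\mid j\in[K]\}. \]
For $S\subseteq[m]$, write $X_S=\bigcup_{i\in S}X_i$. If $y$ is a $Q$-valued assignment whose domain includes $X_i$, then $y[i]\in Q^K$ denotes the tuple whose $j$th entry is $y(j,\sigma_i(j))$. A sequence $b=(b_1,\dots,b_m)$ of \emph{shifts} $b_i\in Q^K$ turns the frame into a system of linear equations, whose $i$th constraint is $y[i]\in C_L+b_i$.

\begin{definition}
The \emph{overlap} of $S\subseteq[m]$ is $K|S|-|X_S|$. A frame is \emph{sparse} if every set $S$ with $|S|\le t_0$ has overlap at most $h|S|$.
\end{definition}

\begin{lemma}\label{lem:sparse}
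There is a sparse frame.
\end{lemma}
\begin{proof}
Choose all the values $\sigma_i(j)$ independently and uniformly. Fix a set $S$ of size $t$, with $1\le t\le t_0$, and reveal the $Kt$ values belonging to it one at a time. The overlap is the number of steps that produce a variable seen before. Whatever the earlier outcomes, each step does so with probability at most $t/\ell$. Hence, the probability that some set of size $t$ has overlap at least $ht$ is at most
\[ \binom mt\binom{Kt}{ht}\Big(\frac t\ell\Big)^{ht}\le\theta(t)^t,\qquad\text{where}\quad\theta(t)=\frac{\ee n}{t}\Big(\frac{\ee Kt}{h\ell}\Big)^h. \]
Since $h\ge1$, we have $\theta(t)\le\theta(t_0)$. By~\eqref{eq:params} and the assumption $a\ge2^{30}$,
\[ \frac{\ee Kt_0}{h\ell}\le\frac{10\ee(\log a)^2}{a}\le a^{-1/2}. \]
Therefore $\theta(t_0)\le\ee r\,a^{-h/2}\le\ee r\,2^{-K/2}\le\ee\,r^{-1/2}\le1/3$. The frame thus fails to be sparse with probability at most $\sum_{t\ge1}3^{-t}=1/2$.
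\end{proof}

We fix a sparse frame from now on.

\subsection{The Graphs}

Given shifts $b$, the graph $\Gamma(b)$ is defined as follows.

\medskip\noindent\textbf{Vertices.}
The vertices are the pairs $(i,w)$ with $i\in[m]$ and $w\in C_L+b_i$. Those with first component $i$ form the \emph{fibre} of $i$.

\medskip\noindent\textbf{Edges.}
Two vertices $(i,w)$ and $(i',w')$ are adjacent if there is a $j\in[K]$ with $\sigma_i(j)=\sigma_{i'}(j)$ and $w_j\ne w'_j$. In other words, they give different values to a common variable. Note that each fibre is a clique.

\medskip
A \emph{mask} is a set $R$ of two-element subsets of $[m]$. We obtain $\Gamma(b,R)$ from $\Gamma(b)$ in two steps. First, delete all edges between the fibres of distinct $i$ and $i'$ whenever $\{i,i'\}\notin R$. Then add a disjoint clique on $n-m|C_L|$ vertices, which we call the \emph{padding}. The result has exactly $n$ vertices, of which fewer than $|C_L|$ are in the padding.

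\subsection{Completeness and Soundness}

When all shifts are zero, the graph has a colouring with few colours.

\begin{lemma}\label{lem:complete}
For every mask $R$, we have $\chi(\Gamma(0,R))\le|C_L|$.
\end{lemma}
\begin{proof}
Give $(i,w)$ the colour $w\in C_L$. Adjacent vertices differ in some coordinate of $w$, so this colouring is proper. There are enough colours for the padding.
\end{proof}

For random shifts, on the other hand, every moderately large set of vertices contains a clique. Call a set of vertices of $\Gamma(b)$ a \emph{transversal} if it has at most one vertex in each fibre.

\begin{lemma}\label{lem:sound}
Let $s\ge2$ be an integer with $q\ge2(s-1)$, and let $t=2q\ell$. There are shifts $b$ such that every transversal of size $t$ in $\Gamma(b)$ contains a clique of size $s$.
\end{lemma}
\begin{proof}
Choose the $b_i$ independently and uniformly. The vertices of $\Gamma(b)$ can be written as $(i,u+b_i)$ with $u\in C_L$, so we may specify a transversal before choosing $b$ by listing $t$ pairs $(i,u)$ with distinct first components. Fix such a list. The $t$ vectors $w=u+b_i$ are then independent and uniform in $Q^K$.

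Fix $j\in[K]$ and divide the $t$ vertices into at most $\ell$ classes according to the value of $\sigma_i(j)$. Vertices in one class with different values of $w_j$ are adjacent. So, if there is no clique of size $s$, the values of $w_j$ in each class lie within a subset of $Q$ of size $q/2$. There are at most $2^{q\ell}$ ways to choose these subsets, and each choice accommodates all $t$ values with probability $2^{-t}$. The condition for $j$ thus holds with probability at most $2^{q\ell-t}=2^{-t/2}$.

These conditions are independent for different $j$, so the transversal has no clique of size $s$ with probability at most $2^{-Kt/2}\le r^{-t}$. As $t\ge4\ell\ge4k$, the number of lists is at most $(\ee n/t)^t<r^t$. A union bound completes the proof.
\end{proof}

\section{Indistinguishability}\label{sec:indist}

We now show that $\Gamma(0,R)\eqk\Gamma(b,R)$ for all shifts $b$ and masks $R$. Duplicator will keep an assignment to the variables of the pebbled constraints and translate each fibre by it. To be able to go on indefinitely, she must respect all equations on these variables that follow from a small number of constraints.

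\subsection{Combining Constraints}

A \emph{combination} is a sequence $\lambda=(\lambda_1,\dots,\lambda_m)$ of vectors in $C^\perp$. Its \emph{size} $\|\lambda\|$ is the number of $i$ with $\lambda_i\ne0$, and it is \emph{short} if $\|\lambda\|\le t_0$. Adding up the corresponding equations gives an equation with left-hand side $\partial\lambda\in\Ft^X$ and right-hand side $\beta(\lambda)\in Q$, where
\[ (\partial\lambda)_{(j,p)}=\sum_{i\,:\,\sigma_i(j)=p}\lambda_{i,j}\qquad\text{and}\qquad\beta(\lambda)=\sum_{i,j}\lambda_{i,j}\,b_{i,j}. \]
Both $\partial$ and $\beta$ are $\Ft$-linear.

\begin{lemma}\label{lem:boundary}
If $\lambda$ is short, then $|\partial\lambda|\ge2h\|\lambda\|$. In particular, if $\lambda$ is short and $|\partial\lambda|\le kK$, then $\|\lambda\|\le t_0/2$.
\end{lemma}
\begin{proof}
Let $S=\{i\mid\lambda_i\ne0\}$. By the choice of $C$, at least $4h|S|$ pairs $(i,j)\in S\times[K]$ have $\lambda_{i,j}=1$. Call a pair $(i,j)\in S\times[K]$ \emph{shared} if the variable $(j,\sigma_i(j))$ also belongs to another constraint of $S$. A variable that lies in $\mu\ge2$ constraints of $S$ accounts for $\mu$ shared pairs and contributes $\mu-1\ge\mu/2$ to the overlap. As the frame is sparse, at most $2h|S|$ pairs are shared. The unshared pairs with $\lambda_{i,j}=1$ give distinct variables in the support of $\partial\lambda$, which proves the first claim. The second follows because $t_0\ge kK/h$.
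\end{proof}

\subsection{Good Assignments}

For $Y\subseteq X$ with $|Y|\le kK$, let $\Lambda_Y$ be the set of short combinations $\lambda$ such that $\partial\lambda$ is supported in $Y$. By Lemma~\ref{lem:boundary}, the members of $\Lambda_Y$ have size at most $t_0/2$, so the sum of any two is again short. Hence $\Lambda_Y$ is a vector space. The same lemma shows that $\partial$ is injective on it.

\begin{definition}
Let $|Y|\le kK$. An assignment $y:Y\to Q$ is \emph{good} if $\sum_{x\in Y}(\partial\lambda)_x\,y(x)=\beta(\lambda)$ for every $\lambda\in\Lambda_Y$.
\end{definition}

The empty assignment is good, since $\Lambda_\emptyset=\{0\}$.

\begin{lemma}\label{lem:good}
Let $Y\subseteq Z\subseteq X$ with $|Z|\le kK$.
\begin{enumerate}
\item The restriction to $Y$ of a good assignment on $Z$ is good.
\item Every good assignment on $Y$ extends to a good assignment on $Z$.
\item If $y$ is a good assignment on $Y$ and $X_i\subseteq Y$, then $y[i]\in C_L+b_i$.
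\end{enumerate}
\end{lemma}
\begin{proof}
The first part holds because $\Lambda_Y\subseteq\Lambda_Z$.

For the second, let $W=\partial\Lambda_Z$, a subspace of $\Ft^Z$. Since $\partial$ is injective on $\Lambda_Z$, the rule $\partial\lambda\mapsto\beta(\lambda)$ defines a linear map $W\to Q$. A good assignment $y$ on $Y$ also defines a linear map $\Ft^Y\to Q$. The two maps agree on $W\cap\Ft^Y=\partial\Lambda_Y$, so they have a common linear extension to $\Ft^Z$. Its values on the unit vectors form a good assignment that extends $y$.

For the third, take any $\nu\in C^\perp$. The combination with $\lambda_i=\nu$ and all other components zero lies in $\Lambda_Y$. Hence $\sum_j\nu_j(y[i]+b_i)_j=0$. As $\nu$ was arbitrary, $y[i]+b_i\in C_L$.
\end{proof}

\subsection{Duplicator's Strategy}

\begin{lemma}\label{lem:game}
For all shifts $b$ and masks $R$, we have $\Gamma(0,R)\eqk\Gamma(b,R)$.
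\end{lemma}
\begin{proof}
Duplicator always uses the identity on the padding, so pebbles placed there may be ignored. Let $S$ be the set of constraints whose fibres hold pebbles. She maintains a good assignment $y$ on $X_S$ such that a pebble on $(i,w)$ in $\Gamma(0,R)$ has its partner on $(i,w+y[i])$ in $\Gamma(b,R)$. At the start, $y$ is empty.

Such a position is a partial isomorphism. Equality is preserved because the map is a translation on each fibre. For adjacency, consider pebbles on $(i,w)$ and $(i',w')$. Whenever $\sigma_i(j)=\sigma_{i'}(j)$, we have $y[i]_j=y[i']_j$, so $w_j\ne w'_j$ if, and only if, $w_j+y[i]_j\ne w'_j+y[i']_j$. The effect of the mask depends only on $i$ and $i'$.

Suppose now that Spoiler lifts a pair of pebbles. Let $S'$ be the set of constraints whose fibres still hold pebbles, so that $|S'|\le k-1$. By Lemma~\ref{lem:good}, the restriction of $y$ to $X_{S'}$ is good, and for each $i\in[m]$ it has a good extension $y_i$ to $X_{S'\cup\{i\}}$. Duplicator plays the map
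\[ (i,w)\mapsto(i,w+y_i[i]). \]
Since $y_i[i]\in C_L+b_i$, this takes each fibre of $\Gamma(0,R)$ bijectively to the corresponding fibre of $\Gamma(b,R)$. If Spoiler puts the pebbles in the fibre of $i$, she continues with the assignment $y_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

Take $L=1$, let $b$ be given by Lemma~\ref{lem:sound} with $s=q=2$, and let $R$ contain all pairs. Put $G=\Gamma(0,R)$ and $H=\Gamma(b,R)$. Then $G\eqk H$ by Lemma~\ref{lem:game}, and $\chi(G)\le|C|\le c$ by Lemma~\ref{lem:complete} and~\eqref{eq:code}. An independent set in $\Gamma(b)$ is a transversal that contains no edge, so it has fewer than $4\ell$ vertices. The padding adds at most one more. Hence $\alpha(H)\le4\ell\le ak$. \qed

\section{Consequences}\label{sec:conseq}

Throughout this section $r=n/k$, and asymptotic notation refers to large $r$, uniformly in $k$.

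\subsection{Cliques, Independent Sets and Colourings}\label{sec:ratios}

The largest ratio is obtained by balancing $a$ against $c$. For large $r$, we may choose $a$ with $\log a=\sqrt{\log r\log\log r}$. Since $\log\log a\le\log\log r$, this gives
\begin{equation}\label{eq:balance}
a=2^{\sqrt{\log r\log\log r}}\qquad\text{and}\qquad c\le2^{20\sqrt{\log r\log\log r}}.
\end{equation}

\begin{theorem}\label{thm:ratio}
Let $\pi$ be any of $\alpha$, $\omega$ and $\chi$. Whenever $r$ exceeds an absolute constant,
\[ r\cdot2^{-21\sqrt{\log r\log\log r}}\;\le\;\rho_\pi(n,k)\;\le\;\lceil r\rceil. \]
In particular, for every $\epsilon>0$, none of these parameters has an $\FPC$ definable $n^{1-\epsilon}$-approximation.
\end{theorem}
\begin{proof}
The graphs of Theorem~\ref{thm:main} have $\alpha(G)\ge n/c$ and $\chi(H)\ge n/(ak)$. Thus $\alpha(G)/\alpha(H)$ and $\chi(H)/\chi(G)$ are both at least $r/(ac)$, and the lower bounds for $\alpha$ and $\chi$ follow from~\eqref{eq:balance}.

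For the upper bounds, let $G\eqk H$ be any graphs on $n$ vertices. If $\alpha(H)<k$, then $\alpha(G)=\alpha(H)$, and otherwise $\alpha(G)/\alpha(H)\le n/k$. Next, divide the vertices of $H$ into $\lceil r\rceil$ sets of size at most $k$. Each induces a graph that also occurs in $G$, and so is $\chi(G)$-colourable. Hence $\chi(H)\le\lceil r\rceil\chi(G)$.

Both bounds for $\omega$ follow from those for $\alpha$ by taking complements.
\end{proof}

Other choices of $a$ give smaller ratios, but make one side of the gap much more extreme.

\begin{corollary}\label{cor:low}
For every $\epsilon>0$ there is a constant $a$ such that, for all $k$ and all $n\ge ak$, there are $n$-vertex graphs $G\eqk H$ with $\chi(G)\le n^{\epsilon}$ and $\alpha(H)\le ak$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with any $a\ge2^{30}$ for which $20\log\log a/\log a\le\epsilon$.
\end{proof}

So, for any function $g$ that tends to infinity, however slowly, $\FPC$ cannot separate the graphs with a clique of size $n^{1-\epsilon}$ from those with no clique of size $g(n)$.

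\begin{corollary}\label{cor:high}
Let $0<\epsilon<1$. Suppose a class of graphs contains all $(\log n)^{40/\epsilon}$-colourable graphs on $n$ vertices, and no graph on $n$ vertices with chromatic number at least $n^{1-\epsilon}$, for all large $n$. Then its counting width is at least $n^{\epsilon/2}$ for all large $n$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:main} with $a=n^{\epsilon/2}$ and $k=\lfloor a\rfloor$. Then $c\le(\log n)^{40/\epsilon}$ and $\chi(H)\ge n/(ak)\ge n^{1-\epsilon}$.
\end{proof}

\subsection{Hereditary Properties}\label{sec:hereditary}

A class $\Pi$ of graphs is \emph{hereditary} if it is closed under isomorphism and induced subgraphs. It is \emph{non-trivial} if it contains arbitrarily large graphs but not all graphs. Let $\alpha_\Pi(G)$ be the largest order of an induced subgraph of $G$ that belongs to $\Pi$.

\begin{theorem}\label{thm:hereditary}
For every non-trivial hereditary class $\Pi$,
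\[ r\cdot2^{-O(\sqrt{\log r\log\log r})}\;\le\;\rho_{\alpha_\Pi}(n,k)\;\le\;r, \]
where the implied constant depends only on $\Pi$.
\end{theorem}
\begin{proof}
The upper bound is proved just as for $\alpha$. For the lower bound, Ramsey's theorem shows that $\Pi$ contains all edgeless graphs or all complete graphs. By taking complements, we may assume the former. Fix a graph $F\notin\Pi$, and let $s\ge2$ be its order. Take $L=\lceil\log 2s\rceil$, take $a$ as in~\eqref{eq:balance}, and let $b$ and $t=2q\ell$ be as in Lemma~\ref{lem:sound}. Put
\[ A=2s^22^{s^2}\qquad\text{and}\qquad T=\lceil At\log r\rceil. \]
We claim that there is a mask $R$ for which every transversal of size $T$ contains an induced copy of $F$ in $\Gamma(b,R)$.

Fix such a transversal $U$. Choose a maximal family of pairwise edge-disjoint cliques of size $s$ in the subgraph of $\Gamma(b)$ induced by $U$, and let $p$ be their number. The edges of these cliques form a graph on $U$ with at most $ps^2/2$ edges. This graph has no independent set of size $t$, since by Lemma~\ref{lem:sound} such a set would contain a further clique that could be added to the family. Tur\'an's theorem now gives $t>T^2/(ps^2+T)$. As $T\ge2t$, it follows that $p\ge T^2/(2s^2t)$.

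Put each pair into $R$ independently with probability $1/2$. Because $U$ is a transversal, distinct edges in $U$ are controlled by distinct pairs. So each of the $p$ cliques becomes a copy of $F$ with probability at least $2^{-s^2}$, independently of the others. The probability that none does is at most
\[ \exp\big(-2^{-s^2}p\big)\le\exp\big(-T^2/(At)\big)\le\exp(-T\log r)<r^{-T}. \]
There are at most $(\ee n/T)^T\le r^T$ choices for $U$, and the claim follows.

With this mask, let $G=\Gamma(0,R)$ and $H=\Gamma(b,R)$. Then $G\eqk H$ by Lemma~\ref{lem:game}, and $\alpha_\Pi(G)\ge\alpha(G)\ge n/c^L$ by Lemma~\ref{lem:complete}. An induced subgraph of $H$ that lies in $\Pi$ meets fewer than $T$ fibres. Allowing for the padding, we get $\alpha_\Pi(H)\le Tc^L$. Since $T=O(ak\log r)$, the ratio is $\Omega\big(r/(ac^{2L}\log r)\big)$, and the result follows from~\eqref{eq:balance}.
\end{proof}

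\subsection{The Lasserre Hierarchy}

Let $H$ be a graph, with a variable $z_v$ for each vertex $v$, and let $k\ge2$. A \emph{pseudo-expectation of degree $k$} for $H$ is a linear functional $\PE$ on real polynomials of degree at most $k$ with the following properties:
\begin{itemize}
\item $\PE[1]=1$, and $\PE[P^2]\ge0$ whenever $P$ has degree at most $k/2$; and
\item $\PE$ vanishes on the multiples of $z_v^2-z_v$ for each vertex $v$, and on the multiples of $z_uz_v$ for each edge $\{u,v\}$.
\end{itemize}
The maximum of $\PE[\sum_vz_v]$ over all such functionals is the degree-$k$ Lasserre bound on $\alpha(H)$, which we denote by $\sos_k(H)$.

Lower bounds on this quantity can be deduced from indistinguishability~\cite{DW,AO}. We instead apply the argument of Grigoriev~\cite{Grigoriev} and Schoenebeck~\cite{Schoenebeck} directly, as it loses nothing in the degree.

\begin{theorem}\label{thm:sos}
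For $k\ge2$, the graph $H$ of Section~\ref{sec:proof} has $\sos_k(H)\ge\lfloor n/c\rfloor$.
\end{theorem}
\begin{proof}
For $u\in\Ft^X$, let $\psi_u:\Ft^X\to\{1,-1\}$ be the character $y\mapsto(-1)^{u\cdot y}$. Define a linear functional $E$ on the span of the characters with $|u|\le kK$, by setting $E(\psi_u)=(-1)^{\beta(\lambda)}$ if $u=\partial\lambda$ for a short combination $\lambda$, and $E(\psi_u)=0$ if there is no such $\lambda$. This is well defined, because $\partial$ is injective on $\Lambda_Y$, where $Y$ is the support of $u$.

For vectors $u$ and $u'$ of weight at most $kK/2$, write $u\sim u'$ if $u+u'=\partial\lambda$ for some short $\lambda$. By Lemma~\ref{lem:boundary}, such a $\lambda$ has size at most $t_0/2$, so $\sim$ is an equivalence relation. If $u$ and $u'$ lie in a class with representative $u_0$, the linearity of $\beta$ gives
\[ E(\psi_u\psi_{u'})=E(\psi_u\psi_{u_0})\,E(\psi_{u'}\psi_{u_0}). \]
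If they lie in different classes, then $E(\psi_u\psi_{u'})=0$. So the matrix with entries $E(\psi_u\psi_{u'})$ is a direct sum of positive semidefinite matrices of rank one.

To define $\PE$, substitute for $z_{(i,w)}$ the indicator function of the condition $y[i]=w$, substitute $0$ for the variables of the padding, and apply $E$. Each indicator depends on only $K$ coordinates of $y$. So $\PE$ is defined on all polynomials of degree at most $k$, and it is non-negative on squares by the previous paragraph. The polynomials $z_v^2-z_v$ and $z_uz_v$, for edges $\{u,v\}$, become identically zero under the substitution. Thus $\PE$ is a pseudo-expectation.

Finally, the sum of the variables in the fibre of $i$ becomes the indicator of $y[i]\in C+b_i$. This is the average of $(-1)^{\beta(\lambda)}\psi_{\partial\lambda}$ over the combinations $\lambda$ that vanish outside component $i$, and $E$ maps each of these terms to $1$. Hence $\PE[\sum_vz_v]=m\ge\lfloor n/c\rfloor$.
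\end{proof}

With $a$ as in Corollary~\ref{cor:low}, we obtain graphs with $\alpha(H)=O(k)$ and $\sos_k(H)\ge\lfloor n^{1-\epsilon}\rfloor$. With $a$ as in~\eqref{eq:balance}, the integrality gap is $(n/k)^{1-o(1)}$. This exponent is again optimal. On any $\lfloor k/2\rfloor$ vertices, a pseudo-expectation agrees with a probability distribution on independent sets, so the gap is always $O(n/k)$.

\section{Conclusion}

We have shown that $k$ variables of counting logic approximate the clique number, the chromatic number and the size of a largest induced subgraph with any non-trivial hereditary property within $(n/k)^{1-o(1)}$, and no better. This gives unconditional counterparts in $\FPC$ of the classical $n^{1-\epsilon}$ hardness results, and it determines the counting width of approximating these parameters up to a factor subpolynomial in the ratio.

Our bounds leave the lower-order term open. For fixed $k$, the factor $\sqrt{\log\log n}$ in the exponent is also present in Tulsiani's gap, but not in Feige's gap for the Lov\'asz function. It enters our proof through the size of the code in Lemma~\ref{lem:code}, which the sphere-packing bound shows cannot be much reduced. Removing it would therefore seem to need a different construction.

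A second question concerns the number of colours in Corollary~\ref{cor:high}. Our method needs polylogarithmically many colours on one side in order to force a polynomial chromatic number on the other. We do not know whether a $3$-colourable graph can be $C^k$-equivalent, for large fixed $k$, to a graph that needs $n^{\Omega(1)}$ colours.

\begin{thebibliography}{99}

\bibitem{ABD} A.~Atserias, A.~Bulatov and A.~Dawar. Affine systems of equations and counting infinitary logic. \emph{Theor. Comput. Sci.}, 410:1666--1683, 2009.

\bibitem{AD} A.~Atserias and A.~Dawar. Definable inapproximability: new challenges for Duplicator. \emph{J. Log. Comput.}, 29:1185--1210, 2019.

\bibitem{AO} A.~Atserias and J.~Ochremiak. Definable ellipsoid method, sums-of-squares proofs, and the isomorphism problem. In \emph{LICS}, 2018.

\bibitem{BES} L.~Babai, P.~Erd\H{o}s and S.~M. Selkow. Random graph isomorphism. \emph{SIAM J. Comput.}, 9:628--635, 1980.

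\bibitem{BHKKMP} B.~Barak, S.~Hopkins, J.~Kelner, P.~Kothari, A.~Moitra and A.~Potechin. A nearly tight sum-of-squares lower bound for the planted clique problem. \emph{SIAM J. Comput.}, 48:687--735, 2019.

\bibitem{BW} E.~Ben-Sasson and A.~Wigderson. Short proofs are narrow---resolution made simple. \emph{J. ACM}, 48:149--169, 2001.

\bibitem{BCGVZ} A.~Bhaskara, M.~Charikar, V.~Guruswami, A.~Vijayaraghavan and Y.~Zhou. Polynomial integrality gaps for strong SDP relaxations of densest $k$-subgraph. In \emph{SODA}, 2012.

\bibitem{BPR} G.~Braun, S.~Pokutta and A.~Roy. Strong reductions for extended formulations. arXiv:1512.04932, 2015.

\bibitem{CFI} J.-Y. Cai, M.~F\"urer and N.~Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 12:389--410, 1992.

\bibitem{Dawar} A.~Dawar. The nature and power of fixed-point logic with counting. \emph{ACM SIGLOG News}, 2(1):8--21, 2015.

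\bibitem{DM} A.~Dawar and B.~Moln\'ar. Undefinability of approximation of 2-to-2 games. In \emph{CSL}, 2025.

\bibitem{DW} A.~Dawar and P.~Wang. Definability of semidefinite programming and Lasserre lower bounds for CSPs. In \emph{LICS}, 2017.

\bibitem{Edit} Edit distance and domination within Weisfeiler--Leman classes. Preprint, arXiv:2612.11574, 2026.

\bibitem{Feige} U.~Feige. Randomized graph products, chromatic numbers, and the Lov\'asz $\vartheta$-function. \emph{Combinatorica}, 17:79--90, 1997.

\bibitem{FGLSS} U.~Feige, S.~Goldwasser, L.~Lov\'asz, S.~Safra and M.~Szegedy. Interactive proofs and the hardness of approximating cliques. \emph{J. ACM}, 43:268--292, 1996.

\bibitem{FK} U.~Feige and J.~Kilian. Zero knowledge and the chromatic number. \emph{J. Comput. Syst. Sci.}, 57:187--199, 1998.

\bibitem{FeigeKogan} U.~Feige and S.~Kogan. The hardness of approximating hereditary properties. Technical report, Weizmann Institute of Science, 2005.

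\bibitem{Grigoriev} D.~Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theor. Comput. Sci.}, 259:613--622, 2001.

\bibitem{Hastad} J.~H{\aa}stad. Clique is hard to approximate within $n^{1-\epsilon}$. \emph{Acta Math.}, 182:105--142, 1999.

\bibitem{Hella} L.~Hella. Logical hierarchies in PTIME. \emph{Inf. Comput.}, 129:1--19, 1996.

\bibitem{LY} C.~Lund and M.~Yannakakis. The approximation of maximum subgraph problems. In \emph{ICALP}, 1993.

\bibitem{Schoenebeck} G.~Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{FOCS}, 2008.

\bibitem{Tulsiani} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{STOC}, 2009. Also ECCC TR08-104.

\bibitem{Zuckerman} D.~Zuckerman. Linear degree extractors and the inapproximability of max clique and chromatic number. \emph{Theory Comput.}, 3:103--128, 2007.

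\end{thebibliography}

\end{document}
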